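\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{{\mathcal{S}p}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}

\title{The isomorphism problem for spherical group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

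\begin{document}
\maketitle

\begin{abstract}
  We construct non-isomorphic finite groups $G$ and $H$ whose spherical
  group rings $\Sph[G]$ and $\Sph[H]$ are equivalent as augmented
  associative ring spectra. Thus the isomorphism problem for group rings
  has a negative answer over the sphere, and a single pair of groups is a
  counterexample over every ring spectrum. The equivalence comes from a
  general lifting theorem: an isomorphism between integral group rings of
  finite groups lifts to the sphere whenever its bimodule is, at each
  prime, a summand of a permutation module.
\end{abstract}

\section{Introduction}

The integral group ring of a finite group $G$ has two descriptions, and
they suggest different answers to the question of how much it remembers.
It is built by taking the elements of $G$ as a \emph{basis}, and in this
form it seems to contain the whole group. It is also the ring of
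\emph{natural operations} on the underlying abelian group of a $G$-module,
and in this form it has no preferred basis. The isomorphism problem, which
goes back to Higman \cite{higman}, asks whether the ring $\Z G$ determines
$G$. It does so if $G$ is metabelian \cite{whitcomb} or nilpotent
\cite{roggenkamp-scott}. On the other hand, Dade found two groups that
cannot be told apart by their group algebras over any field \cite{dade},
and Hertweck found two groups of order $2^{21}97^{28}$ with isomorphic
integral group rings \cite{hertweck}.

Since $\Z$ is the initial ring, Hertweck's groups have isomorphic group
rings over every ordinary ring. In stable homotopy theory the initial ring
is instead the sphere spectrum $\Sph$, and the question arises again. The
spherical group ring $\Sph[G] = \Sigma^\infty_+ G$ is the ring spectrum of
natural operations on a spectrum with $G$-action. An equivalence
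$\Sph[H] \simeq \Sph[G]$ therefore amounts to an equivalence of
$\infty$-categories that commutes with the forgetful functors:
\[
  \xymatrix{
    \Fun(BG,\Sp) \ar[rr]^-{\sim} \ar[dr] && \Fun(BH,\Sp) \ar[dl] \\
    & \Sp
  }
\]
The isomorphism problem over the sphere asks whether this forces $G$ and
$H$ to be isomorphic.

There are reasons to expect the sphere to be more rigid than the integers.
Carmeli, Nikolaus and Yuan have shown that every map of commutative ring
spectra between spherical group rings of finitely generated abelian groups
comes from a group homomorphism \cite{cny}; the corresponding statement
over $\Z$ is false. In the associative case, to lift an isomorphism
$\Z H \cong \Z G$ we must realize the resulting representation of
$H \times G$ by an action on a wedge of spheres. Realization problems of
this kind are obstructed in general, as Carlsson's counterexample to
Steenrod's conjecture shows \cite{carlsson}. The spherical problem is
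therefore not decided by the integral one, and as far as we know it has
not been answered.

In this paper we answer it in the negative.

\begin{thm}\label{thm:main}
  Let $p$ be an odd prime and $q$ a prime with $q \equiv 1 \pmod{p^2}$.
  There are non-isomorphic finite groups $G$ and $H$, of order divisible
  only by the primes $p$ and $q$, with an equivalence
  \[
    \Sph[H] \simeq \Sph[G]
  \]
  of augmented associative ring spectra.
\end{thm}

The groups $G$ and $H$ share a subgroup $G_0$ of index $p$ and a normal
Sylow $q$-subgroup $N$. We first compare their ordinary group rings, in
three steps.
\begin{itemize}
\item Away from $q$, both group rings are products of the group ring of
  $G/N \cong H/N$ and a factor induced from $G_0$.
\item At $q$, both group rings are identified with one factor of the group
  ring of a central product that contains $G$ and $H$.
\item The two resulting isomorphisms differ by conjugation by an element
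  of reduced norm one, and this allows them to be glued.
\end{itemize}
The first two steps use only summands of permutation modules. Our second
result says that this is enough to pass to the sphere.

\begin{thm}\label{thm:lifting}
  Let $G$ and $H$ be any finite groups and $\Theta\co \Z H \to \Z G$ a
  ring isomorphism. Suppose that, for each prime $\ell$, the
  $\Z_\ell[H \times G]$-module $\Z_\ell G$ with action
  $(h,g)\cdot \xi = \Theta(h)\,\xi\, g^{-1}$ is a direct summand of the
  permutation module on a finite $(H \times G)$-set. Then $\Theta$ is
  induced on $\pi_0$ by an equivalence $\Sph[H] \to \Sph[G]$ of
  associative ring spectra.
\end{thm}

It follows from Theorem~\ref{thm:main} that $G$ and $H$ have equivalent
group rings over every ring spectrum, and that $BG$ and $BH$ have the same
Waldhausen $A$-theory. Taking products, we find that arbitrarily many
groups can share a spherical group ring.

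Several of our methods have a history. Comparing group rings one prime at
a time by means of invertible bimodules is the approach of Fr\"ohlich
\cite{frohlich} and of Roggenkamp and Scott \cite{roggenkamp-scott}. The
hypothesis of Theorem~\ref{thm:lifting} is modeled on Rickard's splendid
equivalences \cite{rickard}. Summands of permutation modules over a ring
spectrum were studied by Treumann for $K$-theory \cite{treumann}, and
splitting a spectrum by lifting idempotents is standard in the theory of
classifying spaces \cite{martino-priddy}. Like Hertweck's groups, ours are
extensions of one group of prime-power order by another. We construct them
from scratch, because we need to know the bimodule at every prime, and we
do not decide whether Hertweck's own isomorphism lifts.

\subsection{Outline}

In \S\ref{sec:rings} we collect the facts about ring spectra that we need.
In \S\ref{sec:permutation} we lift summands of permutation modules to the
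$\ell$-complete sphere, and in \S\ref{sec:splendid} we use this to prove
Theorem~\ref{thm:lifting}.

The groups are defined in \S\ref{sec:groups}, where we also show that they
are not isomorphic. In \S\ref{sec:local} we compare their group rings away
from $q$ and at $q$. In \S\ref{sec:global} we glue the two comparisons and
prove Theorem~\ref{thm:main}, and \S\ref{sec:consequences} gives some
consequences. The gluing uses a form of strong approximation, which is
recorded in Appendix~\ref{sec:approximation}.

\section{Ring spectra and bimodules}
\label{sec:rings}

A ring spectrum will mean an associative algebra in the $\infty$-category
$\Sp$. We write $\Sph_\ell$ for the $\ell$-complete sphere and
$\widehat\Sph = \prod_\ell \Sph_\ell$, and we identify an ordinary ring
with its Eilenberg--Mac Lane spectrum. We will use the following standard
facts.

\begin{itemize}
\item For a commutative ring spectrum $k$ and a finite group $\Gamma$, the
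  $\infty$-category $\Fun(B\Gamma,\Mod_k)$ is equivalent to that of left
  modules over $k[\Gamma] = k \otimes \Sigma^\infty_+\Gamma$
  \cite[\S 7.1.2]{lurie}. In particular, a $k$-module with an action of
  $H \times G$ is a $(k[H],k[G])$-bimodule, where $g$ acts on the right
  as $(1,g^{-1})$.
\item The groups $\pi_n\Sph$ are finite for $n > 0$. Hence
  $\pi_*\Sph_\ell = \pi_*\Sph \otimes \Z_\ell$, and the rationalization of
  $\widehat\Sph$ is the ordinary ring
  $\mathbb{A}_f = \widehat\Z \otimes \Q$.
\item We will call a spectrum $L$ \emph{flat} if $\pi_0 L$ is torsion-free
  and the map $\pi_*\Sph \otimes \pi_0 L \to \pi_* L$ is an isomorphism.
  For a finite set $X$, both $\Sph[X]$ and $\Sph_\ell[X]$ are flat. A map
  $\psi$ between flat spectra induces $1 \otimes \pi_0\psi$ on homotopy
  groups, and so it is an equivalence as soon as $\pi_0\psi$ is an
  isomorphism.
\item The Postnikov tower of a connective ring spectrum $R$ is naturally a
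  tower of ring spectra. The space of ring maps from $R$ to an ordinary
  ring $B$ is the discrete set of homomorphisms $\pi_0 R \to B$
  \cite[\S 7.1.3]{lurie}.
\item Limits of ring spectra are computed in $\Sp$
  \cite[\S 3.2.2]{lurie}. Tensoring the arithmetic square
  \cite[\S 2]{bousfield} with $\Sph[G]$, for a finite group $G$, therefore
  gives a pullback of ring spectra
  \begin{equation}\label{eq:square}
    \vcenter{\xymatrix{
      \Sph[G] \ar[r] \ar[d] & \prod_\ell \Sph_\ell[G] \ar[d] \\
      \Q G \ar[r] & \mathbb{A}_f G.
    }}
  \end{equation}
\item If $L$ is a right $R'$-module, an $(R,R')$-bimodule structure on $L$
  determines a ring map $R \to \End_{R'}(L)$, and
  $\End_{R'}(R') \simeq R'$ \cite[\S 4.7.1]{lurie}.
\end{itemize}

\begin{lem}\label{lem:bimodule}
  Let $L$ be an $(R,R')$-bimodule, and let $\xi \in \pi_0 L$ be a class
  such that the corresponding map $R' \to L$ of right modules is an
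  equivalence. Then there is a map of ring spectra $\Phi\co R \to R'$ with
  $r\xi = \xi\,\Phi(r)$ for all $r \in \pi_0 R$.
\end{lem}

\begin{proof}
  Take the composite $R \to \End_{R'}(L) \simeq \End_{R'}(R') \simeq R'$.
\end{proof}

Augmentations impose no further condition.

\begin{lem}\label{lem:augmented}
  If $\Sph[H]$ and $\Sph[G]$ are equivalent as ring spectra, then they are
  equivalent as augmented ring spectra.
\end{lem}

\begin{proof}
  Let $\Phi\co \Sph[H] \to \Sph[G]$ be an equivalence, and let
  $\chi\co \Sph[H] \to \Sph$ be its composite with the augmentation of
  $\Sph[G]$. The diagonal of $H$ gives a ring map
  \[
    \tau\co \Sph[H] \longrightarrow \Sph[H] \otimes \Sph[H]
    \xrightarrow{\ \chi \otimes 1\ } \Sph[H]
  \]
  whose composite with the augmentation of $\Sph[H]$ is $\chi$. On $\pi_0$
  it sends $h$ to $\chi(h)h = \pm h$, and so $\tau$ is an equivalence. The
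  equivalence $\Phi\tau^{-1}$ then preserves augmentations.
\end{proof}

\section{Permutation modules}
\label{sec:permutation}

In this section $\ell$ is a prime, $\Gamma$ is a finite group, and $X$ is a
finite $\Gamma$-set. We regard $U = \Sph_\ell[X]$ as an object of
$\Fun(B\Gamma,\Mod_{\Sph_\ell})$. Its $\Sph_\ell$-linear endomorphisms form
a connective ring spectrum $Y$ with an action of $\Gamma$, and
$\pi_0(Y^{h\Gamma})$ is the ring of homotopy classes of equivariant
self-maps of $U$.

\begin{lem}\label{lem:surjective}
  The ring map
  \[
    \pi_0(Y^{h\Gamma}) \to (\pi_0 Y)^\Gamma
    = \End_{\Z_\ell\Gamma}(\Z_\ell[X])
  \]
  is surjective.
\end{lem}

\begin{proof}
  Finite sums and finite products of spectra agree, and so $Y$ is
  equivariantly equivalent to the function spectrum
  $F((X \times X)_+,\Sph_\ell)$. Therefore
  \[
    Y^{h\Gamma} \simeq F\bigl(((X \times X)_{h\Gamma})_+,\Sph_\ell\bigr).
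  \]
  Under this equivalence $(\pi_0 Y)^\Gamma$ is the group of
  $\Z_\ell$-valued functions on the orbit set $(X \times X)/\Gamma$, and
  the map in question restricts a cohomology class to one point in each
  component. Pullback along
  $(X \times X)_{h\Gamma} \to (X \times X)/\Gamma$ gives an additive
  section.
\end{proof}

This section need not be multiplicative, but idempotents can still be
lifted.

\begin{lem}\label{lem:idempotent}
  Every idempotent $\epsilon \in (\pi_0 Y)^\Gamma$ is the image of an
  idempotent in $\pi_0(Y^{h\Gamma})$.
\end{lem}

\begin{proof}
  Let $Y_n = (\tau_{\leq n}Y)^{h\Gamma}$. These form a tower of ring
  spectra with limit $Y^{h\Gamma}$, and $\pi_0 Y_0 = (\pi_0 Y)^\Gamma$.
  For $i > 0$ the group $\pi_i Y$ is finite, and so are all the groups
  $H^s(\Gamma;\pi_i Y)$. By induction on $n$, the group $\pi_1 Y_n$ and
  the kernel of $\pi_0 Y_n \to \pi_0 Y_0$ are finite. The Milnor sequence
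  now gives an isomorphism of rings
  \[
    \pi_0(Y^{h\Gamma}) \cong \lim_n \pi_0 Y_n.
  \]

  By Lemma~\ref{lem:surjective} there is a compatible sequence of elements
  $\beta_n \in \pi_0 Y_n$ with $\beta_0 = \epsilon$. All positive powers of
  $\beta_n$ lie over $\epsilon$, and so they form a finite cyclic
  semigroup. Such a semigroup contains exactly one idempotent; call it
  $\epsilon_n$. The image of $\epsilon_{n+1}$ in $\pi_0 Y_n$ is an
  idempotent power of $\beta_n$, and hence equals $\epsilon_n$. The
  sequence $(\epsilon_n)$ is the required idempotent.
\end{proof}

\begin{prop}\label{prop:summand}
  For any direct summand $B$ of the $\Z_\ell\Gamma$-module $\Z_\ell[X]$,
  there is an object $L \in \Fun(B\Gamma,\Mod_{\Sph_\ell})$ whose
  underlying spectrum is flat and such that $\pi_0 L \cong B$ as
  $\Z_\ell\Gamma$-modules.
\end{prop}

\begin{proof}
  Let $\epsilon$ be an equivariant projection onto $B$, and lift it by
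  Lemma~\ref{lem:idempotent} to an equivariant self-map $\tilde\epsilon$
  of $U$. Let $L$ be the colimit of
  \[
    U \xrightarrow{\tilde\epsilon} U \xrightarrow{\tilde\epsilon} U
    \to \cdots.
  \]
  Since $U$ is flat, $\tilde\epsilon$ acts as $1 \otimes \epsilon$ on
  $\pi_* U = \pi_*\Sph \otimes \Z_\ell[X]$. Thus
  $\pi_* L \cong \pi_*\Sph \otimes B$.
\end{proof}

\section{Splendid isomorphisms}
\label{sec:splendid}

Throughout this section $G$ and $H$ are arbitrary finite groups.

\begin{defn}
  The \emph{bimodule} of an algebra isomorphism
  $\Theta\co \Z_\ell H \to \Z_\ell G$ is the module $\Z_\ell G$, with
  $H \times G$ acting by $(h,g)\cdot\xi = \Theta(h)\,\xi\,g^{-1}$. We say
  that $\Theta$ is \emph{splendid} if its bimodule is a direct summand of
  $\Z_\ell[X]$ for some finite $(H \times G)$-set $X$.
\end{defn}

For a unit $\nu$ we write $c_\nu$ for the inner automorphism
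$\xi \mapsto \nu\xi\nu^{-1}$. Left multiplication by
$\nu \in (\Z_\ell G)^\times$ identifies the bimodules of $\Theta$ and
$c_\nu\Theta$. Thus one of these is splendid if and only if the other is.

In this language, Theorem~\ref{thm:lifting} reads as follows.

\begin{thm*}
  Let $\Theta\co \Z H \to \Z G$ be a ring isomorphism such that
  $\Theta \otimes \Z_\ell$ is splendid for every prime $\ell$. Then
  $\Theta$ is induced by an equivalence of ring spectra
  $\Sph[H] \to \Sph[G]$.
\end{thm*}

\begin{proof}
  Fix $\ell$. Proposition~\ref{prop:summand}, applied to
  $\Gamma = H \times G$, gives a flat
  $(\Sph_\ell[H],\Sph_\ell[G])$-bimodule $L$ such that $\pi_0 L$ is the
  bimodule of $\Theta \otimes \Z_\ell$. The class $1 \in \Z_\ell G$
  determines a map $\Sph_\ell[G] \to L$ of right modules. This map is an
  isomorphism on $\pi_0$, and hence an equivalence. By
  Lemma~\ref{lem:bimodule}, we obtain a ring map
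  \[
    \Phi_\ell\co \Sph[H] \to \Sph_\ell[H] \to \Sph_\ell[G]
  \]
  that sends $h \in \pi_0\Sph[H]$ to $\Theta(h)$.

  The maps $\Phi_\ell$ assemble to a ring map
  $\Sph[H] \to \prod_\ell \Sph_\ell[G]$, and $\Theta$ also defines a ring
  map $\Sph[H] \to \Z H \to \Q G$. The two composites to $\mathbb{A}_f G$
  agree on $\pi_0$. As $\mathbb{A}_f G$ is an ordinary ring, they are
  homotopic as ring maps. The pullback square \eqref{eq:square} therefore
  produces a ring map $\Phi\co \Sph[H] \to \Sph[G]$. It induces $\Theta$
  on $\pi_0$ because $\Z G \to \Q G$ is injective, and it is an
  equivalence because its source and target are flat.
\end{proof}

\begin{exam}
  Suppose that $\Theta\co \Z_\ell H \to \Z_\ell G$ carries a Sylow
  $\ell$-subgroup $Q$ of $H$ into a conjugate of $G$ in
  $(\Z_\ell G)^\times$. Then its bimodule restricts to a permutation
  module for $Q \times G$. This subgroup has index prime to $\ell$, so the
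  bimodule is a summand of the module induced from its restriction, and
  $\Theta$ is splendid. An isomorphism $\Z H \to \Z G$ with this property
  at every prime thus lifts to the sphere.
\end{exam}

\section{A pair of groups}
\label{sec:groups}

From now on we fix an odd prime $p$, a prime $q \equiv 1 \pmod{p^2}$, and an
integer $j \geq 4$ such that $p^{j+1}$ does not divide $q-1$.

\subsection{The Sylow $p$-subgroup}

Let $D$ be the metacyclic group
\[
  D = \langle x,y \mid x^{p^{j+1}} = y^{p^j} = 1,\
  yxy^{-1} = x^{1+p}\rangle
  \cong \Z/p^{j+1} \rtimes \Z/p^j.
\]
Let $A \cong (\Z/p^2)^3$ be written multiplicatively, with basis $z,a,b$.
We let $x$ and $y$ fix $z$ and act on the other generators by
\[
  x\co a \mapsto az,\quad b \mapsto b; \qquad\qquad
  y\co a \mapsto a^{1-p},\quad b \mapsto bz.
\]
Both $yxy^{-1}$ and $x^{1+p}$ send $a$ to $az^{1+p}$ and fix $b$, and both
$x^{p^2}$ and $y^{p^2}$ act trivially. So these formulas define an action
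of $D$ on $A$.

\begin{defn}
  Let $P = A \rtimes D$, and let $P_0$ be the kernel of the homomorphism
  $P \to \Z/p$ that sends $x$ to $1$ and kills $y$ and $A$. We set
  \[
    m = z^p, \qquad M = \langle m\rangle, \qquad w = x^{p^j}, \qquad
    T = M \times D \subset P.
  \]
\end{defn}

The elements $z$, $m$ and $w$ are central in $P$, and $m$ and $w$ have
order $p$.

\begin{lem}\label{lem:outside}
  Let $g$ be an element of $P$ that is not in $P_0$.
  \begin{enumerate}
  \item Every character of $A$ fixed by $g$ is trivial on $z$.
  \item The element $g^{p^j}$ generates $\langle w\rangle$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Write $g = a_0 s$, where $a_0 \in A$ and $s = x^i y^n$ with $i$ prime to
  $p$. If $n$ is prime to $p$, we use $gbg^{-1} = bz^n$. If $p$ divides
  $n$, then $y^n$ fixes $a$ and $gag^{-1} = az^i$. In either case a
  character fixed by $g$ kills a generator of $\langle z\rangle$. This
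  proves the first claim.

  For the second, put $\rho = (1+p)^n$. For every $k \geq 0$ we have
  \[
    s^{p^k} = x^{i(1+\rho+\dots+\rho^{p^k-1})}\,y^{np^k}.
  \]
  The sum $1+\rho+\dots+\rho^{p^k-1}$ is a product of $k$ factors of the
  form $1+\sigma+\dots+\sigma^{p-1}$ with $\sigma \equiv 1 \pmod p$. Since
  $p$ is odd, each factor is congruent to $p$ modulo $p^2$, and so the sum
  is congruent to $p^k$ modulo $p^{k+1}$. It follows that $s^{p^2}$
  centralizes $A$ and that $s^{p^j} = w^i$. Now $g^{p^2} = a_1 s^{p^2}$ for
  some $a_1 \in A$, and therefore
  $g^{p^4} = a_1^{p^2}s^{p^4} = s^{p^4}$. As $j \geq 4$, we conclude that
  $g^{p^j} = w^i$.
\end{proof}

\subsection{The Sylow $q$-subgroup}

Choose $\zeta \in \F_q^\times$ of order $p$. Let $V$ be the $\F_q D$-module
induced from the character $w \mapsto \zeta$ of $\langle w\rangle$. It has
dimension $d \geq 2$, and $w$ acts on it as the scalar $\zeta$. We view $V$
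as a $T$-module on which $M$ acts trivially, and form the $P$-modules
\[
  W = \Ind_T^P V = \bigoplus_{i \in P/T} V_i, \qquad
  W' = \Ind_T^P \Lambda^2 V = \bigoplus_{i \in P/T} \Lambda^2 V_i.
\]
The exterior product in each summand gives a $P$-equivariant alternating
map $[-,-]\co W \times W \to W'$.

\begin{defn}
  Let $N$ be the set $W \times W'$ with the group law
  \[
    (\omega_1,\omega_1')(\omega_2,\omega_2') =
    \bigl(\omega_1+\omega_2,\
    \omega_1'+\omega_2'+\tfrac12[\omega_1,\omega_2]\bigr).
  \]
\end{defn}

This group has exponent $q$. Its commutator subgroup is $W'$, its
abelianization is $W$, and its commutator pairing is $[-,-]$. The group $P$
acts on $N$, and $M$ acts trivially.

\begin{lem}\label{lem:free}
  Let $e = |N|^{-1}\sum_{n \in N} n$. An element $g$ of $P$ that is not in
  $P_0$ fixes no primitive central idempotent of $\Q N$ other than $e$.
\end{lem}

\begin{proof}
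  These idempotents correspond to the Galois orbits of irreducible complex
  characters of $N$. Such characters take values in $\Q(\mu_q)$, whose
  Galois group has order $q-1$. If $g$ fixes the idempotent belonging to a
  character $\theta$, then $g\theta = \gamma\theta$ for some $\gamma$ in
  this Galois group. The two actions commute, and so
  $g^k\theta = \gamma^k\theta$ for all $k$.

  Let $k$ be the product of $p^j$ and the prime-to-$p$ part of $q-1$. By
  the choice of $j$ we have $\gamma^k = 1$, and by Lemma~\ref{lem:outside}
  the element $g^k$ generates $\langle w\rangle$. So $w$ fixes $\theta$.
  However, $w$ acts on $W$ by $\zeta \neq 1$ and on $W'$ by
  $\zeta^2 \neq 1$, and so $N \rtimes \langle w\rangle$ is a Frobenius
  group with kernel $N$. The only irreducible character of $N$ fixed by
  $w$ is then the trivial one \cite[Theorem 6.34]{isaacs}.
\end{proof}

\subsection{The groups $G$ and $H$}

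\begin{defn}
  Let $G = N \rtimes P$ and $G_0 = N \rtimes P_0$. Let
  $C = \langle c\rangle$ be cyclic of order $p^2$, and let $E$ be the
  central product of $G$ and $C$ in which $c^p$ is identified with the
  central element $m$ of $G$. We define
  \[
    x' = xc, \qquad H = \langle G_0,x'\rangle \subset E.
  \]
\end{defn}

Thus $G$ and $H$ are isoclinic in the sense of Hall \cite{hall}. The
quotient $E/G_0$ is elementary abelian with basis $x$ and $c$, and so $G_0$
has index $p$ in both groups. The element $x'$ acts on $G_0$ in the same
way as $x$, and
\begin{equation}\label{eq:power}
  (x')^p = m\,x^p.
\end{equation}
We have $H = N \rtimes P'$, where $P' = \langle P_0,x'\rangle$.

\begin{prop}\label{prop:different}
  The groups $G$ and $H$ are not isomorphic.
\end{prop}

\begin{proof}
  For $\omega = (\omega_i) \in W$, the linear map
  $[\omega,-]\co W \to W'$ has rank $d-1$ times the number of nonzero
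  components $\omega_i$. The elements for which this rank is at most $d-1$
  therefore form the union of the $V_i$, and the $V_i$ are the maximal
  subspaces contained in this union. It follows that every automorphism of
  $N$ permutes the subspaces $V_i$ of its abelianization.

  The group $N$ is the normal Sylow $q$-subgroup of both $G$ and $H$. The
  quotients $P$ and $P'$ have the same image in the automorphism group of
  $W$, and both permute the $V_i$ transitively. An isomorphism $G \cong H$
  would thus give an isomorphism between the stabilizers of a summand in
  $P$ and in $P'$.

  In $P$, the stabilizer of the summand indexed by the identity coset is
  $T = M \times D$. This group surjects onto $(\Z/p)^3$, and so it cannot
  be generated by two elements. In $P'$, the stabilizer $T'$ of the same
  summand contains $x'$ and meets $P_0$ in
  $T \cap P_0 = \langle m,x^p,y\rangle$. Hence
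  $T' = \langle x',m,x^p,y\rangle$. But
  \[
    yx'y^{-1} = x^{1+p}c = (x')^{1+p}\,m^{-1}.
  \]
  So $m$ lies in $\langle x',y\rangle$, and by \eqref{eq:power} so does
  $x^p$. Therefore $T'$ is generated by two elements and is not isomorphic
  to $T$.
\end{proof}

\section{Local isomorphisms}
\label{sec:local}

The isomorphisms in this section all restrict to the identity on $G_0$. We
write ${}^x\xi = x\xi x^{-1}$.

\begin{lem}\label{lem:twist}
  Let $k$ be a commutative ring and $u$ a central unit of $kG_0$ such that
  \[
    u \cdot {}^xu \cdots {}^{x^{p-1}}u = m.
  \]
  Then there is a unique isomorphism of $k$-algebras
  $\Theta_u\co kH \to kG$ that is the identity on $kG_0$ and sends $x'$ to
  $ux$.
\end{lem}

\begin{proof}
  Conjugation by $ux$ agrees with conjugation by $x$ on $kG_0$, and the
  hypothesis says that $(ux)^p = m\,x^p$. By \eqref{eq:power}, these are
  the relations that define $H$ as an extension of $G_0$. The resulting
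  homomorphism takes the $kG_0$-basis $\{(x')^i\}_{0 \leq i < p}$ of $kH$
  to the $kG_0$-basis $\{(ux)^i\}_{0 \leq i < p}$ of $kG$.
\end{proof}

\subsection{Away from $q$}

Let $\Lambda = \Z[1/q]$. Since $N$ is a $q$-group, the primitive central
idempotents of $\Q N$ lie in $\Lambda N$. By Lemma~\ref{lem:free}, the
group $P/P_0$ acts freely on the set of $P_0$-orbits of those different
from $e$. Choose one $P_0$-orbit from each $P/P_0$-orbit, let $f_0$ be the
sum of all the idempotents in the chosen orbits, and put
$f_i = x^i f_0 x^{-i}$. This gives a decomposition
\[
  1 = e + f_0 + \dots + f_{p-1}
\]
into orthogonal central idempotents of $\Lambda G_0$. Conjugation by $x$
fixes $e$ and permutes the $f_i$ cyclically.

The element $ze$ is central in $\Lambda G$, because
$e\Lambda G \cong \Lambda P$. Hence
\begin{equation}\label{eq:u}
  u = ze + mf_0 + f_1 + \dots + f_{p-1}
\end{equation}
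is a central unit of $\Lambda G_0$. The product of its conjugates under
$1,x,\dots,x^{p-1}$ is $z^pe + m(1-e) = m$, and so Lemma~\ref{lem:twist}
gives an isomorphism $\Theta_u\co \Lambda H \to \Lambda G$.

\begin{prop}\label{prop:away}
  For every prime $\ell \neq q$, the isomorphism
  $\Theta_u \otimes \Z_\ell$ is splendid.
\end{prop}

\begin{proof}
  The bimodule is the direct sum of $e\Z_\ell G$ and $(1-e)\Z_\ell G$. The
  first summand is $\Z_\ell P$. On it $G$ acts on the right through $P$,
  the subgroup $G_0 \subset H$ acts on the left through $P_0$, and $x'$
  acts by left multiplication by $zx$. All of these permute the basis $P$.

  For the second summand, consider the map of bimodules
  \[
    \Z_\ell H \otimes_{\Z_\ell G_0} f_0\Z_\ell G \to (1-e)\Z_\ell G,
    \qquad \eta \otimes \xi \mapsto \Theta_u(\eta)\,\xi.
  \]
  Its source is the direct sum of the submodules
  $(x')^i \otimes f_0\Z_\ell G$ for $0 \leq i < p$. Since
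  $(ux)^if_0 = f_i(ux)^i$ and $ux$ is a unit, the $i$-th of these is
  carried bijectively onto $f_i\Z_\ell G$. So the map is an isomorphism.
  Finally, $f_0$ is a central idempotent of $\Z_\ell G_0$, and so the source
  is a direct summand of the permutation module
  \[
    \Z_\ell H \otimes_{\Z_\ell G_0} \Z_\ell G
    = \Z_\ell[H \times_{G_0} G]. \qedhere
  \]
\end{proof}

\subsection{At $q$}

Because $q \equiv 1 \pmod{p^2}$, the ring $\Z_q$ contains the $p^2$-th roots
of unity. So $\Z_q C$ and $\Z_q M$ are products of copies of $\Z_q$, indexed
by the characters of $C$ and $M$. Choose one extension to $C$ of each
character of $M$, taking the trivial extension of the trivial character.
Let $\delta \in \Z_q C$ be the sum of the idempotents of the chosen
characters. Multiplication by $\delta$ is then an isomorphism
$\Z_q M \to \delta\Z_q C$.

Define $v \in \Z_q M$ by $\delta v = \delta c$. This is a central unit of
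$\Z_q G$ of augmentation $1$, and $v^p = m$. Lemma~\ref{lem:twist} gives an
isomorphism $\Theta_v\co \Z_q H \to \Z_q G$.

\begin{prop}\label{prop:at}
  The isomorphism $\Theta_v$ is splendid.
\end{prop}

\begin{proof}
  Let $H$ act on $E$ on the left and $G$ on the right. The idempotent
  $\delta$ is central in $\Z_q E$, and so $\delta\Z_q E$ is a summand of the
  permutation module $\Z_q[E]$. Since
  $\Z_q E = \Z_q G \otimes_{\Z_q M} \Z_q C$, multiplication by $\delta$ is
  a ring isomorphism $\Z_q G \to \delta\Z_q E$. We have
  $\delta x' = \delta vx$, and so this isomorphism identifies the bimodule
  of $\Theta_v$ with $\delta\Z_q E$.
\end{proof}

\section{The global equivalence}
\label{sec:global}

Both $\Theta_u$ and $\Theta_v$ extend to isomorphisms
$\Q_q H \to \Q_q G$. We now compare these extensions.

\begin{prop}\label{prop:compare}
  There is a unit $t \in \Q_q G$ such that $\Theta_u = c_t\Theta_v$ and
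  such that $t$ has determinant $1$ in every irreducible representation of
  $G$ over $\overline{\Q}_q$.
\end{prop}

\begin{proof}
  Let $e_z$ be the average of the elements of $\langle z\rangle$. The
  characters of $A$ take values in $\Q_q$, and $1-e_z$ is the sum of the
  idempotents of those characters that are nontrivial on $z$. By
  Lemma~\ref{lem:outside}, the group $P/P_0$ acts freely on the set of
  $P_0$-orbits of these idempotents. We choose orbits as in the definition
  of the $f_i$, and multiply by $e$. Since
  $e\Q_q G_0 \cong \Q_q P_0$, the result is a decomposition
  \[
    e(1-e_z) = f'_0 + \dots + f'_{p-1}, \qquad f'_i = x^if'_0x^{-i},
  \]
  into orthogonal central idempotents of $\Q_q G_0$.

  Put $n_i = \frac{p-1}{2} - i$ for $0 \leq i < p$, and define
  \[
    t = ee_z + \sum_{i=0}^{p-1} v^{n_i}f_i
             + \sum_{i=0}^{p-1} (vz^{-1})^{n_i}f'_i.
  \]
  This is a central unit of $\Q_q G_0$. Hence $c_t\Theta_v$ is the identity
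  on $\Q_q G_0$ and sends $x'$ to $t\,({}^xt)^{-1}vx$. To show that it
  equals $\Theta_u$, we check the identity $t\,({}^xt)^{-1} = uv^{-1}$ on
  each idempotent, using \eqref{eq:u}.
  \begin{itemize}
  \item On $ee_z$ both sides are $1$, because $z$ acts trivially and
    $v \in \Z_q M$ has augmentation $1$.
  \item On $f_i$ with $i > 0$, the left side is
    $v^{n_i-n_{i-1}} = v^{-1}$, and $u$ acts as $1$.
  \item On $f_0$ the left side is
    $v^{n_0-n_{p-1}} = v^{p-1} = mv^{-1}$, and $u$ acts as $m$.
  \item On $f'_i$ the left side is $(vz^{-1})^{-1}$ if $i > 0$ and
    $(vz^{-1})^{p-1}$ if $i = 0$. Both equal $zv^{-1}$, because
    $v^p = m = z^p$, and $u$ acts as $z$.
  \end{itemize}

  It remains to compute determinants. The idempotents $ee_z$, $\sum f_i$
  and $\sum f'_i$ are central in $\Q_q G$ and have sum $1$, and so exactly
  one of them acts as the identity in a given irreducible representation.
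  In the first case $t$ acts as the identity. In the second case the $f_i$
  are conjugate and so have a common rank $r$, and $v$ acts as a scalar
  $\lambda$. The determinant of $t$ is then $\lambda^{r\sum n_i}$, which is
  $1$ because $\sum n_i = 0$. The third case is the same, with the $f'_i$
  in place of the $f_i$ and the central element $vz^{-1}e$ in place of
  $v$.
\end{proof}

\begin{prop}\label{prop:integral}
  There is a ring isomorphism $\Theta\co \Z H \to \Z G$ such that
  $\Theta \otimes \Z_\ell$ is splendid for every prime $\ell$.
\end{prop}

\begin{proof}
  The group $G$ has odd order. By Corollary~\ref{cor:factor}, the unit $t$
  of Proposition~\ref{prop:compare} can be written as $t = \mu^{-1}\nu$,
  with $\mu \in (\Lambda G)^\times$ and $\nu \in (\Z_q G)^\times$. Define
  \[
    \Theta = c_\mu\Theta_u = c_\nu\Theta_v\co \Q_q H \to \Q_q G.
  \]
  The first expression shows that $\Theta$ maps $\Lambda H$ onto
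  $\Lambda G$, and the second that it maps $\Z_q H$ onto $\Z_q G$. As
  $\Lambda \cap \Z_q = \Z$, it restricts to an isomorphism
  $\Z H \to \Z G$.

  For $\ell \neq q$, the map $\Theta \otimes \Z_\ell$ differs from
  $\Theta_u \otimes \Z_\ell$ by an inner automorphism of $\Z_\ell G$, and so
  it is splendid by Proposition~\ref{prop:away}. Likewise
  $\Theta \otimes \Z_q = c_\nu\Theta_v$ is splendid by
  Proposition~\ref{prop:at}.
\end{proof}

We can now prove Theorem~\ref{thm:main}, in the following form.

\begin{thm*}
  The groups $G$ and $H$ of \S\ref{sec:groups} are not isomorphic, but
  $\Sph[H]$ and $\Sph[G]$ are equivalent as augmented ring spectra.
\end{thm*}

\begin{proof}
  The first statement is Proposition~\ref{prop:different}. By
  Theorem~\ref{thm:lifting}, the isomorphism of
  Proposition~\ref{prop:integral} lifts to an equivalence of ring spectra
  $\Sph[H] \to \Sph[G]$. Lemma~\ref{lem:augmented} converts this into an
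  augmented equivalence.
\end{proof}

\section{Consequences}
\label{sec:consequences}

We close with some examples of what the equivalence implies. The groups
$G$ and $H$ are those of \S\ref{sec:groups}; for instance, one may take
$p = 3$, $q = 19$ and $j = 4$.

\begin{exam}
  For any ring spectrum $R$, tensoring with $R$ gives an equivalence
  $R[H] \simeq R[G]$ of ring spectra under and over $R$. Thus no choice of
  coefficients separates the two groups.
\end{exam}

\begin{exam}
  Passing to modules gives an equivalence
  $\Fun(BG,\Sp) \simeq \Fun(BH,\Sp)$ that preserves underlying spectra.
  Since the equivalence of rings is augmented, it also commutes with the
  functors that equip a spectrum with the trivial action. It therefore
  commutes with their adjoints, the homotopy orbits and the homotopy fixed
  points.
\end{exam}

\begin{exam}
  Applying algebraic $K$-theory gives an equivalence
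  $A(BG) \simeq A(BH)$ of Waldhausen $A$-theory spectra. Applying
  topological Hochschild homology gives an equivalence
  $\Sigma^\infty_+ LBG \simeq \Sigma^\infty_+ LBH$ of cyclotomic spectra,
  where $L$ denotes the free loop space \cite[\S IV.3]{nikolaus-scholze}.
\end{exam}

\begin{exam}
  For any $n$, the groups $G^i \times H^{n-i}$ with $0 \leq i \leq n$ are
  pairwise non-isomorphic, by the Krull--Remak--Schmidt theorem. Their
  spherical group rings are all equivalent to $\Sph[G]^{\otimes n}$. There
  is therefore no bound on the number of finite groups with a given
  spherical group ring.
\end{exam}

\begin{rmk}
  Theorem~\ref{thm:main} is sharp in two respects. Two primes are needed,
  since a group of prime-power order is already determined by
  $\pi_0\Sph[G] = \Z G$ \cite{roggenkamp-scott}. Also, the equivalence
  cannot preserve the comultiplication, even up to homotopy, because $G$ is
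  the group of grouplike elements of $\Z G$.
\end{rmk}

\appendix
\section{Strong approximation}
\label{sec:approximation}

For a finite-dimensional semisimple $\Q$-algebra $B$, let $\SL_1(B)$ be the
algebraic group over $\Q$ of elements of reduced norm one. Over a field
extension $K$ of $\Q$, its points are the elements of $B \otimes K$ that
have determinant $1$ on every simple module over $B \otimes \overline{K}$.
The following is the strong approximation theorem of Eichler and Kneser for
these groups.

\begin{thm}[{\cite[Theorem 7.12]{platonov-rapinchuk}}]
  \label{thm:approximation}
  If no simple factor of $B$ is a totally definite quaternion algebra, then
  $\SL_1(B)(\Q)$ is dense in $\SL_1(B)(\mathbb{A}_f)$.
\end{thm}

\begin{cor}\label{cor:factor}
  Let $\Gamma$ be a group of odd order and $q$ a prime. Every element $t$ of
  $\SL_1(\Q\Gamma)(\Q_q)$ has the form $\mu^{-1}\nu$, where
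  $\mu \in (\Z[1/q]\Gamma)^\times$ and $\nu \in (\Z_q\Gamma)^\times$.
\end{cor}

\begin{proof}
  The irreducible characters of $\Gamma$ have odd degree, and so no simple
  factor of $\Q\Gamma$ is a quaternion algebra. The elements of
  $\prod_\ell(\Z_\ell\Gamma)^\times$ of reduced norm one form an open
  subgroup $\Omega$ of $\SL_1(\Q\Gamma)(\mathbb{A}_f)$. Let $\tilde t$ be
  the adelic point with component $t$ at $q$ and $1$ elsewhere. By
  Theorem~\ref{thm:approximation}, the open set $\Omega\tilde t^{-1}$
  contains a rational point $\mu$. Then $\mu$ is a unit of $\Z_\ell\Gamma$
  for every $\ell \neq q$, and hence a unit of $\Z[1/q]\Gamma$, while
  $\nu = \mu t$ is a unit of $\Z_q\Gamma$.
\end{proof}

\end{document}
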